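\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,a4wide}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\s}{\mathfrak s}
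\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Minimal tori of generic conformal type]{Minimal tori of generic conformal type in spheres and complex projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for almost every conformal structure on the torus, every weakly conformal harmonic map into a sphere or complex projective space, of any dimension, is isotropic, i.e., is the twistor projection of a horizontal holomorphic curve. Thus the classifications of minimal $2$-spheres by Calabi and by Eells and Wood remain valid on a generic torus. In particular, on such a torus, nilconformal harmonic maps into these spaces have finite uniton number, and almost complex maps into the $6$-sphere are superminimal. The proof applies the Ax--Schanuel theorem for periods to the closing conditions on the spectral curve.
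\end{abstract}

\maketitle

\section{Introduction}

A map from a Riemann surface to a Riemannian manifold is \emph{harmonic} if it is a critical point of the energy; the non-constant weakly conformal harmonic maps are the \emph{branched minimal immersions}. When the target is $S^n$ or $\CP^n$, the best understood are the \emph{isotropic}, or \emph{superminimal}, ones. They are the projections of horizontal holomorphic curves in a twistor space, and are given by explicit algebraic formulae. E.~Calabi \cite{calabi} and J.~Eells and J.~C.~Wood \cite{eells-wood} showed that every harmonic map from the $2$-sphere to these targets is isotropic, and R.~L.~Bryant \cite{bryant} showed that every compact Riemann surface has an isotropic minimal immersion into $S^4$; see \cite{caniato} for recent work in this direction.

Already in genus one there are other minimal surfaces, such as the Clifford torus. They are \emph{nilconformal}, the condition which M.~Svensson and Wood \cite{SW} relate to the existence of a $J_2$-holomorphic twistor lift in the sense of \cite{burstall-rawnsley}. In \cite[Example 5.10]{SW}, a torus of this kind is used to show that a nilconformal harmonic map need not have finite uniton number. All non-isotropic minimal tori are described by integrable systems \cite{pinkall-sterling,hitchin,BFPP,burstall,mcintosh}, subject to transcendental closing conditions on a spectral curve. These conditions have many solutions \cite{carberry,carberry-mcintosh}, but the description does not tell us for which conformal structures they can be solved. We show that they almost never can. Write $M_\tau=\C/(\Z+\tau\Z)$.

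\begin{theorem}\label{th:main}
There is a subset $\X$ of the upper half plane, which is a countable union of points and real-analytic arcs, with the following property. If $\tau\notin\X$ then, for every $n$, every weakly conformal harmonic map from $M_\tau$ to $S^n$ or to $\CP^n$ is isotropic.
\end{theorem}

In particular, $\X$ is meagre and has measure zero. The theorem gives an explicit classification of all branched minimal immersions of a generic torus into spheres and complex projective spaces, see Corollary \ref{co:class}.

For flat minimal tori in spheres, the statement follows from \cite{bryant-flat}. For immersions into $S^3$, it can be deduced from Sard's theorem, since such surfaces are isothermic and so are critical points of the projection to Teichm\"uller space \cite{BPP}; this argument is not available in higher codimension. In general, a count of parameters suggests the theorem. The difficulty is that the closing conditions might be dependent along a special family of spectral curves, whose genus is not bounded in advance. We do not prove that the exceptional set is countable, nor do we treat surfaces of higher genus or targets of higher rank.

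We argue as follows. If the theorem were false, there would be a family of spectral curves with constant periods along which $\tau$ varies freely. A reciprocity law shows that a certain algebraic function, the spectral counterpart of the energy, is constant on this family, and so on its Zariski closure. By the Ax--Schanuel theorem \cite{BCFN,bakker-tsimerman}, the periods can be moved inside that closure by the whole algebraic monodromy group. Together with the Hodge--Riemann relations, this forces a splitting of the relevant part of the cohomology of the spectral curve. It also yields a degeneration of the curve, which we show to be incompatible with the splitting.

In \S\ref{sec:spectral}, we construct the spectral data and reduce Theorem \ref{th:main} to a statement about families of such data, Theorem \ref{th:family}. In \S\ref{sec:energy}, we prove the reciprocity law and apply the Ax--Schanuel theorem. The splitting and the degeneration are found in \S\ref{sec:hodge}.

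In \S\ref{sec:applications}, we give consequences for twistor lifts, for almost complex maps into $S^6$ and for harmonic maps into $G_2/\mathrm{SO}(4)$.

The last section contains the proof of the result on degenerating curves used in \S\ref{sec:hodge}.

\section{Preliminaries}\label{sec:prelims}

\subsection{Isotropic harmonic maps}\label{subsec:isotropic}
We identify a map $\varphi:M\to\CP^n$ with a line subbundle of $M\times\C^{n+1}$. If $\varphi$ is harmonic, its \emph{Gauss bundles} are defined by $G^{(0)}(\varphi)=\varphi$ and by letting $G^{(j+1)}(\varphi)$ be the image of the $\partial$-second fundamental form of $G^{(j)}(\varphi)$, with zeros filled out. The \emph{isotropy order} of $\varphi$ is the largest $r$ such that $\varphi\perp G^{(j)}(\varphi)$ for $1\le j\le r$. The map is weakly conformal if and only if $r\ge2$, and is called \emph{isotropic} if $r=\infty$. A harmonic map into $S^n$ is called isotropic if its composition with the totally geodesic immersion $S^n\to\R P^n\subset\CP^n$ is. It therefore suffices to prove Theorem \ref{th:main} for $\CP^n$.

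\subsection{Differentials of the second kind}\label{subsec:second-kind}
Let $\Sigma$ be a compact connected Riemann surface and $S\subset\Sigma$ a finite set. A meromorphic differential is \emph{of the second kind} if it has no residues. Those which are regular on $S$ represent all classes in $H^1(\Sigma,S;\C)$, and the class vanishes exactly for the differentials of meromorphic functions which are constant on $S$. If $\omega$ is of the second kind and regular on $S$, and $\eta$ is meromorphic with at most simple poles on $S$ and no residues elsewhere, we set
\begin{equation}\label{pairing}
\langle\omega,\eta\rangle=\sum_{p\notin S}\res_p\Bigl(\int\!\omega\Bigr)\eta\,,
\end{equation}
using any local primitives of $\omega$. By the residue theorem, this depends on $\omega$ only through its class in $H^1(\Sigma,S;\C)$.

For two differentials of the second kind, we write $(\omega,\omega')$ for the corresponding sum over all points of $\Sigma$. This is a constant multiple of the intersection form on $H^1(\Sigma,\C)$. Let $C$ be the \emph{Weil operator}, equal to $\ii$ on $H^{1,0}$ and to $-\ii$ on $H^{0,1}$. The \emph{Hodge inner product} $h(a,b)=\int a\wedge*\bar b$ of harmonic forms is a constant multiple of $(a,C\bar b)$.

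Note that a differential whose only pole is a double pole is exact if and only if $\Sigma$ has genus zero.

\subsection{Variations of Hodge structure and the Ax--Schanuel theorem}\label{subsec:VHS}
Let $B$ be a smooth connected complex algebraic variety carrying an algebraic family of pairs $(\Sigma,S)$. The spaces $V=H^1(\Sigma,S)$ form an admissible graded-polarizable variation of mixed Hodge structure, with Gauss--Manin connection $\nabla$. The Deligne splitting of each fibre is $V_\C=I^{1,0}\oplus I^{0,1}\oplus I^{0,0}$, where $I^{1,0}=F^1$ is the space of holomorphic differentials.

Let $\G$ be the \emph{algebraic monodromy group}, i.e., the Zariski closure of the monodromy of $V$. It is defined over $\Q$; after passing to a finite \'etale cover of $B$, we assume that it is connected. Let $\g\subset\End V$ be its Lie algebra. We need the following standard facts \cite{deligne,schmid,andre,CDK}.

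\begin{enumerate}
\item[(H1)] At each point of $B$, $\g$ is a mixed Hodge substructure of $\End V$. In a local flat trivialization, the Hodge filtrations of $V$ lie in one orbit of $\G(\C)$, and those of $H^1(\Sigma)$ lie in one orbit of $\G(\R)$.
\item[(H2)] Outside a countable union of proper subvarieties of $B$, the group $\G$ is contained in the Mumford--Tate group. At such a \emph{Hodge generic} point, every rational Hodge substructure $L$ of $H^1(\Sigma)$ extends to a subvariation over $B$, and every Hodge endomorphism of $L$ commutes with $\g$.
\end{enumerate}

Fix a base point, with fibre $V_0$. The \emph{period torsor} $\Omega\to B$ is the Zariski closure, in the algebraic bundle of isomorphisms from $V_0\otimes\C$ to the de Rham cohomology, of the flat leaf $\mathcal L$ through the identity. It is a principal $\G(\C)$-bundle with a flat algebraic connection. The Ax--Schanuel theorem is due in the following form to B.~Bakker and J.~Tsimerman, building on \cite{BCFN}.

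\begin{theorem}\label{th:AS}\cite[Theorem 1.1]{bakker-tsimerman}
Let $W\subset\Omega$ be an irreducible algebraic subvariety and $N$ an irreducible component of\/ $W\cap\mathcal L$. If $\dim W-\dim N<\dim\G$, then the projection of $N$ lies in a proper algebraic subvariety of $B$.
\end{theorem}

\section{Harmonic tori and their spectral data}\label{sec:spectral}

\subsection{Construction of the spectral data}

\begin{definition}\label{def:data}
A \emph{spectral datum} consists of a compact connected Riemann surface $\Sigma$, a meromorphic function $\lambda$, points $P,Q\in\Sigma$, meromorphic differentials $\Theta_1,\Theta_2$, and distinct complex numbers $\tau,\wt\tau$, such that
\begin{enumerate}
\item[(i)] for some $k\ge3$, $\lambda$ has a zero of order $k$ at $P$ and a pole of order $k$ at $Q$, and $\lambda$ is unramified on $S=\lambda^{-1}(1)$;
\item[(ii)] $\Theta=\Theta_2-\wt\tau\,\Theta_1$ has a double pole at $P$ and no other pole, and $\wt\Theta=\Theta_2-\tau\,\Theta_1$ has a double pole at $Q$ and no other pole.
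\end{enumerate}
It is \emph{integral} if $\Theta_1$ and $\Theta_2$ define classes in $H^1(\Sigma,S;\Z)$. It is \emph{real} if $\wt\tau=\bar\tau$ and there is an antiholomorphic involution $\sigma$ of $\Sigma$, with fixed set $\{|\lambda|=1\}$, such that $\lambda\circ\sigma=1/\bar\lambda$, $\sigma(P)=Q$ and $\sigma^*\Theta_j=\overline{\Theta_j}$.
\end{definition}

The next result is essentially contained in the work of F.~E.~Burstall \cite{burstall} and I.~McIntosh \cite{mcintosh}. We give a proof, since we need this precise form.

\begin{proposition}\label{pr:data}
If there is a non-isotropic weakly conformal harmonic map $\varphi:M_\tau\to\CP^n$, then there is a real integral spectral datum with this value of $\tau$.
\end{proposition}

\begin{proof}
Let $\varphi$ have isotropy order $k-1$, so that $k\ge3$. Set $\psi_j=G^{(j)}(\varphi)$ for $0\le j\le k-2$, and let $\psi_{k-1}$ be the orthogonal complement of their sum. We recall the following from \cite{burstall}. The trivial connection is $D+A\,\dd z-A^*\dd\bar z$, where $D$ preserves each $\psi_j$ and $A$ maps $\psi_j$ to $\psi_{j+1}$ (indices mod $k$). On $\psi_0$, $A^k$ is a non-zero constant $a^k$. The connections
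\[
\dd_\zeta=D+\zeta^{-1}A\,\dd z-\zeta A^*\dd\bar z\qquad(\zeta\in\C^*)
\]
are flat, and are unitary for $|\zeta|=1$. If $\varpi=e^{2\pi\ii/k}$ and $T$ acts as $\varpi^j$ on $\psi_j$, then $T\dd_{\varpi\zeta}T^{-1}=\dd_\zeta$. Finally, $(\psi_j)$ is of \emph{finite type}: on the universal cover $\C$ there is a field of endomorphisms $\kappa(\zeta)=\sum_{|j|\le d}\zeta^j\kappa_j$, with $d\equiv1$ mod $k$, such that
\[
\dd_\zeta\kappa(\zeta)=0,\qquad\kappa_{-d}=A,\qquad T\kappa(\varpi\zeta)T^{-1}=\kappa(\zeta),\qquad\kappa(1/\bar\zeta)=-\kappa(\zeta)^*.
\]
The lattice translates of $\kappa$ have the same properties and form a bounded subset of a finite-dimensional space. By averaging them, we may take $\kappa$ to be defined on $M_\tau$.

Since $A$ has rank $k$, it is semisimple, with simple eigenvalues $\varpi^ja$ and all other eigenvalues zero. The polynomial $\det(\nu-\kappa(\zeta))$ is independent of $z$, and depends on $\zeta$ only through $\lambda=\zeta^k$. Near $\lambda=0$, its roots $\nu=\zeta^{-d}(\varpi^ja+O(\zeta))$ are simple and form a single branch, with local coordinate $\zeta$. Let $\Sigma$ be the smooth compact model of the irreducible curve in the $(\lambda,\nu)$-plane which contains this branch, and let $P$ be the point $\zeta=0$ of the branch.

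The involution $\sigma(\lambda,\nu)=(1/\bar\lambda,-\bar\nu)$ fixes all points of this curve with $|\lambda|=1$. Hence it acts on $\Sigma$, with fixed set $\{|\lambda|=1\}$. As the fixed set is a smooth curve, $\lambda$ is unramified on it. Put $Q=\sigma(P)$.

At all but finitely many points of $\Sigma$, the eigenvalue $\nu$ is simple, and its eigenlines form a $\dd_\zeta$-parallel line bundle over $M_\tau$. Let $\mu_\gamma$ be the holonomy of this bundle along $\gamma\in\Z+\tau\Z$. It is an eigenvalue of the holonomy of $\dd_\zeta$. So it extends to a nowhere zero holomorphic function on $\{\lambda\neq0,\infty\}$, which equals $1$ on $S$ and has modulus $1$ on $\{|\lambda|=1\}$. By reflection, $\mu_\gamma\circ\sigma=1/\bar\mu_\gamma$.

For small $\zeta$, the spectral subbundles of $\zeta^d\kappa(\zeta)$ belonging to the eigenvalues near $a$ and near $0$ are $\dd_\zeta$-parallel, and depend holomorphically on $\zeta$, including at $\zeta=0$. The connections induced on them have the forms $\zeta^{-1}a\,\dd z+O(1)$ and $O(1)$, respectively. Hence $\log\mu_\gamma=-a\gamma/\zeta+O(1)$ at $P$, while $\mu_\gamma^{\pm1}$ is bounded at the other zeros of $\lambda$. The behaviour at the poles of $\lambda$ follows on applying $\sigma$. We may therefore take $\Theta_1=(2\pi\ii)^{-1}\dd\log\mu_1$ and $\Theta_2=(2\pi\ii)^{-1}\dd\log\mu_\tau$.
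\end{proof}

\subsection{Families of spectral data}\label{subsec:families}
From now on we order the points of $S$. A spectral datum then has no automorphisms, since an automorphism which preserves $\lambda$ and fixes a point of $S$ is the identity near that point. So the spectral data with given genus, $\deg\lambda$ and $k$ are parametrized by a complex algebraic variety $\mathcal S$ carrying a universal family.

Let $\Delta=\mathcal D\times\overline{\mathcal D}\subset\C^2$, where $\mathcal D$ is a disc in the upper half plane and $\overline{\mathcal D}$ is its complex conjugate. We use coordinates $(\tau,\wt\tau)$ on $\Delta$, and call the points with $\wt\tau=\bar\tau$ \emph{real}. A holomorphic function which vanishes at the real points vanishes on $\Delta$.

\begin{theorem}\label{th:family}
There is no holomorphic map $\Delta\to\mathcal S$ which assigns to each $(\tau,\wt\tau)$ an integral spectral datum with these values of $\tau$ and $\wt\tau$, and to each real point a real datum.
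\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:main} from Theorem \ref{th:family}]
Replacing a datum by
\[
\bigl(\overline\Sigma,\,1/\bar\lambda,\,Q,\,P,\,\overline{\Theta_1},\,\overline{\Theta_2},\,\overline{\wt\tau},\,\bar\tau\bigr)
\]
defines an antiholomorphic involution of $\mathcal S$. The real data are its fixed points at which $\lambda$ is unramified over the unit circle; indeed, for these, $\sigma$ acts on $\{|\lambda|=1\}$ as a covering transformation fixing $S$, and so trivially. Since the periods are locally holomorphic functions on $\mathcal S$, the real integral data form a real-analytic set. Taking all values of the discrete invariants, they form a countable union of connected real-analytic manifolds. Let $\X$ be the part of their image under $\tau$ which lies in the upper half plane.

If $\tau$ had rank two at some point over the upper half plane, it would have a local real-analytic section. The holomorphic extension of this section to a bidisc would have constant periods, contradicting Theorem \ref{th:family}. So the rank is at most one. By the constant rank theorem and induction on dimension, $\X$ is a countable union of points and real-analytic arcs. Proposition \ref{pr:data} completes the proof.
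\end{proof}

We prove Theorem \ref{th:family} in the next two sections. \emph{We suppose there that a family over $\Delta$ as in that theorem is given}, and derive a contradiction. We may shrink $\Delta$ about any real point.

\section{The energy along a family}\label{sec:energy}

\subsection{A reciprocity law}
Given a spectral datum, call a differential \emph{admissible} if it is of the second kind, with at most double poles at $P$ and $Q$ and no other poles. For admissible $\omega,\omega'$, define the skew-symmetric pairing
\[
\E(\omega,\omega')=\res_P\Bigl(\int\!\omega\Bigr)\omega'-\res_Q\Bigl(\int\!\omega\Bigr)\omega'.
\]
We call the algebraic function $E=\E(\Theta_1,\Theta_2)$ on $\mathcal S$ the \emph{energy}. Thus
\begin{equation}\label{E}
\E(\Theta,\wt\Theta)=(\tau-\wt\tau)E.
\end{equation}
Set $f=(1+\lambda)/(1-\lambda)$. Its poles are simple and lie on $S$. Since $k\ge3$, the functions $f-1$ and $f+1$ vanish to order at least three at $P$ and $Q$, respectively; this is the way in which conformality of the harmonic map enters. Hence
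\begin{equation}\label{Ef}
\E(\omega,\omega')=\langle\omega,f\omega'\rangle.
\end{equation}
Further, for a holomorphic differential $\alpha$, we have
\begin{equation}\label{Ehol}
\E(\alpha,\Theta)=(\alpha,\Theta),\qquad\E(\alpha,\wt\Theta)=-(\alpha,\wt\Theta).
\end{equation}

The following should be compared with the variation formulae in \cite{hitchin-WZ} and with the Whitham deformations of \cite{carberry-ogilvie}.

\begin{lemma}\label{le:reciprocity}
Let $\omega,\omega'$ be holomorphic families of admissible differentials on any holomorphic family of spectral data. Then, with $\nabla$ the Gauss--Manin connection on $H^1(\Sigma,S)$,
\begin{equation}\label{reciprocity}
\dd\,\E(\omega,\omega')=\langle\nabla\omega,f\omega'\rangle-\langle\nabla\omega',f\omega\rangle.
\end{equation}
In particular, $E$ is constant on $\Delta$.
\end{lemma}

\begin{proof}
Consider a family with one parameter $u$. Let $x,y$ be local primitives of $\omega,\omega'$ depending holomorphically on $u$, and let a dot denote the derivative in $u$ at fixed $\lambda$. In a local coordinate $w$ on the fibres,
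\[
\dot x=\partial_ux-(\partial_u\lambda/\partial_w\lambda)\,\partial_wx .
\]
So $\dd\dot x$ is a global differential of the second kind, regular on $S$. It represents $\nabla\omega$, as we see by transporting relative cycles with $\lambda$ fixed. The right-hand side of \eqref{reciprocity} is thus the sum over $p\notin S$ of the residues of $f\cdot(\dot x\,\dd y-\dot y\,\dd x)$. Now
\[
\dot x\,\dd y-\dot y\,\dd x=\partial_ux\,\dd y-\partial_uy\,\dd x ,
\]
so only $P$ and $Q$ contribute. At $P$ take $w=\lambda^{1/k}$. The last expression has a pole of order at most three, so that $f$ may be replaced by $1$, and the residue is $\partial_u\res_P(x\,\dd y)$. Similarly, the residue at $Q$ is $-\partial_u\res_Q(x\,\dd y)$.
\end{proof}

\subsection{Real data}
For a real integral datum, the class of $\wt\Theta$ in $H^1(\Sigma,\C)$ is the conjugate of the class $\theta$ of $\Theta$. So there are holomorphic differentials $\alpha,\beta$ with
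\begin{equation}\label{alpha-beta}
\theta=[\Theta]=\alpha+\bar\beta,\qquad\bar\theta=[\wt\Theta]=\beta+\bar\alpha.
\end{equation}

\begin{lemma}\label{le:positive}
For a real integral datum, $\E(\Theta-\alpha,\wt\Theta-\beta)>0$.
\end{lemma}

\begin{proof}
Let $c=\res_P\bigl(\int(\Theta-\alpha)\bigr)(\wt\Theta-\beta)$. Since $(\bar\beta,\bar\alpha)=0$, the quantity in question is $2c$. There is a single-valued harmonic function $u$ on $\Sigma\setminus\{P\}$ with $\dd u=\Theta-\alpha-\bar\beta$. The map $\omega\mapsto\overline{\sigma^*\omega}$ preserves types and takes $\Theta$ to $\wt\Theta$. Hence $u'=\bar u\circ\sigma$ satisfies $\dd u'=\wt\Theta-\beta-\bar\alpha$, and is harmonic and non-constant on $\Sigma_+=\{|\lambda|\le1\}$. Along $\partial\Sigma_+$ we have $\overline{u'}=u$ and $*\dd\overline{u'}=-*\dd u$. Green's formula gives
\[
2\int_{\Sigma_+}|\dd u'|^2=\int_{\partial\Sigma_+}(u*\!\dd u'-u'*\!\dd u)=4\pi c,
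\]
where the second equality is obtained by shrinking the contour to $P$.
\end{proof}

\begin{lemma}\label{le:genus0}
The curves of the family over $\Delta$ have positive genus.
\end{lemma}

\begin{proof}
Suppose that they have genus zero, and consider the real points of $\Delta$. The primitive $x$ of $\Theta$ which vanishes at the first point of $S$ is an isomorphism $\Sigma\to\C\cup\{\infty\}$. It maps the fixed set of $\sigma$ to a circle $|x-x_0|=R$. Then $\wt\Theta=\dd\bigl(R^2/(x-x_0)\bigr)$, so that $\E(\Theta,\wt\Theta)=2R^2$. By \eqref{E} and Lemma \ref{le:reciprocity}, $R^2/\operatorname{Im}\tau$ is constant.

The set $S$ has at least three points. By integrality, $x$ maps three of them to distinct points $n_2-\bar\tau n_1$ of the circle, with $n_1,n_2$ independent of $\tau$. These form a triangle whose area is a fixed multiple of $\operatorname{Im}\tau$, and whose shape ranges over an open set as $\tau$ varies. But the area of a triangle divided by the square of its circumradius is twice the product of the sines of its angles, which is not constant on any open set of shapes.
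\end{proof}

\subsection{Moving the periods}\label{subsec:moving}
Let $B$ be a connected finite \'etale cover of the smooth locus of the Zariski closure of the image of $\Delta$ in $\mathcal S$, chosen so that $\G$ is connected. After shrinking, we may regard $\Delta$ as a Zariski dense submanifold of $B$. By Lemma \ref{le:reciprocity}, \emph{$E$ is constant on $B$}.

Choose the base point in $\Delta$ and trivialize $V$ near $\Delta$ by flat sections. This identifies $\Omega$, near $\Delta$, with the set of pairs $(b,g)$ with $g\in\G(\C)$. Let $W\subset\Omega$ be the Zariski closure of $\Delta\times\{1\}$. The classes of $\Theta_1,\Theta_2$ in $V$ are algebraic sections of the de Rham bundle, and are equal on $\Delta$ to constant integral vectors $\hat v_1,\hat v_2$. Therefore
\begin{equation}\label{on-W}
[\Theta_j](b)=g\,\hat v_j\qquad\text{for }(b,g)\in W,\quad j=1,2.
\end{equation}

\begin{lemma}\label{le:moving}
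After shrinking $\Delta$, the following hold at each of its points.

{\rm (i)} $W$ is smooth, and $(g,\tau,\wt\tau):W\to\G(\C)\times\C^2$ is a submersion.

{\rm (ii)} For all $\xi\in\g_\C$,
\begin{equation}\label{key}
\langle\xi\hat v_1,f\Theta_2\rangle=\langle\xi\hat v_2,f\Theta_1\rangle.
\end{equation}
\end{lemma}

\begin{proof}
(i) The connection form $g^{-1}\dd g$ is algebraic, so its restriction to $W$ has maximal rank $r$ on a smooth Zariski open subset. We may assume that this subset contains $\Delta\times\{1\}$. There, $W\cap\{g=1\}$ is a manifold of dimension $\dim W-r$. Its projection contains $\Delta$ and so is Zariski dense in $B$. By Theorem \ref{th:AS}, $r=\dim\G$, i.e., $g$ is a submersion. Since $\tau,\wt\tau$ are coordinates on $\Delta\times\{1\}$, on which $g$ is constant, (i) follows.

(ii) By (i) and \eqref{on-W}, there is a tangent vector to $B$ along which $\nabla\Theta_j=\xi\hat v_j$ for $j=1,2$. Now apply \eqref{reciprocity} and the constancy of $E$.
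\end{proof}

\section{The Hodge structure generated by the periods}\label{sec:hodge}

By (H2) and the Zariski density of $\Delta$, we may choose a real point $b_0\in\Delta$ which is Hodge generic. Let $v_1,v_2$ be the images of $\hat v_1,\hat v_2$ in $H^1(\Sigma,\Q)$, and let $L$ be the smallest rational Hodge substructure at $b_0$ which contains them. It extends to a subvariation over $B$, and is non-zero by Lemma \ref{le:genus0}. Let $\h$ be the image of $\g$ in $\End L$. This is a Hodge substructure, and $\g\to\h$ is a surjective morphism of mixed Hodge structures. For $\xi\in\h$ we have $(\xi a,b)=(\xi b,a)$.

Define $v:\R^2\to L_\R$ on the standard basis by $ve_j=v_j$. Put $e=e_2-\wt\tau e_1$ and $\wt e=e_2-\tau e_1$, so that $ve=[\Theta]$ and $v\wt e=[\wt\Theta]$. Let $I$ be the endomorphism of $\C^2$ with $Ie=\ii e$ and $I\wt e=-\ii\wt e$. At a real point, $I$ is the complex structure of $M_\tau$.

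\subsection{Two orthogonality relations}

\begin{lemma}\label{le:orthogonal}
At each real point of $\Delta$,

{\rm (i)} $(\xi\theta,\bar\theta)=0$ for all $\xi\in\h^{1,-1}\oplus\h^{-1,1};$

{\rm (ii)} $(C\theta,\theta)=0$.
\end{lemma}

\begin{proof}
(i) Lift $\xi\in\h^{1,-1}$ to $F^1\g$; it then maps $V_\C$ into the holomorphic differentials. Equation \eqref{key} remains true when the pair $\Theta_1,\Theta_2$ is replaced by $\Theta,\wt\Theta$. By \eqref{Ef} and \eqref{Ehol}, it reads $-(\xi\theta,\bar\theta)=(\xi\bar\theta,\theta)$. So $(\xi\theta,\bar\theta)=0$. The case $\xi\in\h^{-1,1}$ follows by conjugation.

(ii) Let a dot denote the derivative along $\Delta$ in the direction $\partial/\partial\tau$, at the given point. By (H1), the derivative of $F^1V$ is represented by some $\xi\in\g_\C$. On subtracting an element of $F^0\g$, we may assume that $\xi$ has only components of types $(-1,q)$. It then annihilates $I^{0,1}\oplus I^{0,0}$, and its image in $\h$ lies in $\h^{-1,1}$.

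Let $\alpha_j$ be the $I^{1,0}$-component of $\hat v_j$. We can extend it to a holomorphic family of holomorphic differentials with $\nabla\alpha_j=\xi\alpha_j=\xi\hat v_j$ at the given point. Since $\nabla\Theta_j=0$ on $\Delta$, equations \eqref{reciprocity} and \eqref{key} show that
\[
\E(\alpha_1,\Theta_2)-\E(\alpha_2,\Theta_1)
\]
has derivative zero. By \eqref{Ehol}, this function is $-\ii\{(\alpha_1,vIe_2)-(\alpha_2,vIe_1)\}$. Hence
\[
\bigl\{(\xi v_1,vIe_2)-(\xi v_2,vIe_1)\bigr\}+\bigl\{(v_1^{1,0},v\dot Ie_2)-(v_2^{1,0},v\dot Ie_1)\bigr\}=0.
\]
Each bracket is the alternation of a bilinear form on $\C^2$, so we may evaluate it on the basis $e,\wt e$ instead. The first becomes $-2\ii(\xi\theta,\bar\theta)$, which vanishes by (i). As $\dot Ie=0$ and $\dot I\wt e=2\ii e/(\tau-\wt\tau)$, the second becomes a non-zero multiple of $(\theta^{1,0},\theta^{0,1})$. This is therefore zero, which is equivalent to (ii).
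\end{proof}

\subsection{The splitting}
The relations just found say that $v$ is a minimal vector in the sense of G.~Kempf and L.~Ness \cite{kempf-ness}, simultaneously for a two-parameter family of inner products. This determines the variation $L$ over $\Delta$.

\begin{lemma}\label{le:splitting}
There is a flat identification $L_\R=\R^2\otimes(\M_+\oplus\M_-)$ over $\Delta$ such that, with $\varepsilon=\pm1$ on $\M_\pm$,

{\rm (i)} $vw=w\otimes(m_++m_-)$ for some $m_\pm\in\M_\pm$ and all $w\in\R^2;$

{\rm (ii)} $C=I\otimes\varepsilon$ at each real point, and $1\otimes\varepsilon$ is self-adjoint for $h;$

{\rm (iii)} $\h_\R$ contains $\slt(\R)\otimes1$ and $\slt(\R)\otimes\varepsilon$.
\end{lemma}

\begin{proof}
At each real point, give $L_\R$ the Hodge inner product, $\R^2$ the inner product $\det(\cdot\,,I\,\cdot)$, and $\Hom(\R^2,L_\R)$ the inner product $\tr(v^*v')$. The Lie algebra $\mathfrak l=\h_\R\oplus\slt(\R)$ acts on the last space by $(\xi,z)v'=\xi v'-v'z$. It is closed under adjoints, since $\xi^*=-C\xi C^{-1}$ and $z^*=-IzI^{-1}$. We claim that
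\begin{equation}\label{minimal}
Zv\perp v\quad\text{for all $Z\in\mathfrak l$, at every real point.}
\end{equation}
This is clear if $Z$ is skew-adjoint. A self-adjoint $\xi$ lies in $\h^{1,-1}\oplus\h^{-1,1}$, as does $C\xi$, and $\tr(v^*\xi v)$ is a multiple of $(C\xi\theta,\bar\theta)$. This vanishes by Lemma \ref{le:orthogonal}(i). Part (ii) of that lemma says that $v^*v$ is scalar, so $\tr(v^*vz)=0$. This proves \eqref{minimal}.

Move in any direction through the real points. By (H1), $\dot C=C\xi$ and $\dot I=Iz$ for some self-adjoint $Z_0=(\xi,z)\in\mathfrak l$, and the derivative of the inner product on $\Hom(\R^2,L_\R)$ is represented by $Z_0$. Differentiating \eqref{minimal} gives $Zv\perp Z_0v$ for all $Z$. Thus
\begin{equation}\label{Z0}
Z_0v=0.
\end{equation}

Let $\s=\{Z\in\mathfrak l:Zv=0\}$. This subalgebra is defined over $\Q$. It is closed under adjoints, since \eqref{minimal} applied to $[Z,Z^*]$ gives $|Z^*v|=|Zv|$. By \eqref{Z0}, its projection to $\slt(\R)$ contains all self-adjoint elements, and so is onto. The common kernel of the elements of $\s\cap\h_\R$ is a rational subspace of $L_\R$ which contains $v_1,v_2$ and is stable under $C$, i.e., is a Hodge substructure. By the minimality of $L$, we have $\s\cap\h_\R=0$. So $\s$ is the graph of a homomorphism $\rho:\slt\to\h$, defined over $\Q$, with
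\[
\rho(z)v=vz,\qquad\rho(IzI^{-1})=C\rho(z)C^{-1}.
\]
The isotypic component of the standard representation of $\slt$ in $L$ is rational, is stable under $C$, and contains $v_1,v_2$. By minimality again, it is $L$. So $L_\R=\R^2\otimes\M$, with $\rho(z)=z\otimes1$ and $vw=w\otimes m$ for some $m\in\M$.

Since $C(I^{-1}\otimes1)$ commutes with $\rho$, we have $C=I\otimes\varepsilon$ with $\varepsilon^2=1$. By \eqref{Z0}, $\dot C=C\rho(z)=\dot I\otimes\varepsilon$, so that $\varepsilon$ is constant; let $\M_\pm$ be its eigenspaces. As $1\otimes\varepsilon=-C\rho(I)$ is a product of commuting skew-adjoint operators, it is self-adjoint. Finally, $\h_\R$ is stable under $\operatorname{ad}C$, so it contains $[C,z\otimes1]=[I,z]\otimes\varepsilon$. Taking brackets with $\slt(\R)\otimes1$ gives (iii).
\end{proof}

We draw two conclusions. First, by analytic continuation from the real points, $F^1L=e\otimes\M_+\oplus\wt e\otimes\M_-$ on $\Delta$. This is an algebraic condition on $\Omega$, so that
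\begin{equation}\label{F-on-W}
F^1L(b)=g\bigl(e\otimes\M_+\oplus\wt e\otimes\M_-\bigr)\qquad\text{for }(b,g)\in W.
\end{equation}
Second, let $\alpha,\beta$ be given by \eqref{alpha-beta} at $b_0$. Then $\bar\alpha=\wt e\otimes m_+$ and $\bar\beta=e\otimes m_-$. By (H2), a Hodge endomorphism of $L$ at $b_0$ commutes with $\h$, and so with $1\otimes\varepsilon$. Hence
\begin{equation}\label{separated}
h(p\bar\beta,\bar\alpha)=0\quad\text{for every Hodge endomorphism $p$ of $L$ at $b_0$}.
\end{equation}
Both $\bar\alpha$ and $\bar\beta$ are non-zero, since they are the classes of $\wt\Theta-\beta$ and $\Theta-\alpha$, and the genus is positive.

\subsection{Rescaling}
We contradict \eqref{separated} by means of the following result, which will be proved in \S\ref{sec:degeneration}.

\begin{proposition}\label{pr:degeneration}
Let $(\Sigma,P,Q)$ be an algebraic family of smooth compact curves with two distinct marked points, over a smooth algebraic curve. Suppose that $H^1(\Sigma,\Q)$ contains a constant Hodge structure $L$. Let $\omega$ and $\omega'$ be algebraic families of differentials whose only poles are double poles at $P$ and $Q$, respectively, and whose classes are constant non-zero vectors $U,U'\in L^{0,1}$. If\/ $\res_P(\int\omega)\,\omega'$ has a pole at some puncture of the base, then $h(pU,U')\neq0$ for some Hodge endomorphism $p$ of $L$.
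\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:family}]
By Lemma \ref{le:splitting}, the Weil operator $C$ of $L$ at $b_0$ lies in $\h_\R$. Lift it to $\hat C\in\g_\R$. By Lemma \ref{le:moving}(i), there is a holomorphic arc $u\mapsto(b(u),\exp u\hat C)$ in $W$, with $b(0)=b_0$, on which $\tau$ and $\wt\tau$ are constant. By \eqref{F-on-W}, the Hodge structure of $L$ is constant along this arc. In particular, the flat classes $\alpha$ and $\beta$ are still represented by holomorphic differentials. With $t=e^{-\ii u}$, equation \eqref{on-W} gives, in $H^1(\Sigma,\C)$,
\begin{equation}\label{scaled}
[\Theta]=t^{-1}\alpha+t\bar\beta,\qquad[\wt\Theta]=t^{-1}\beta+t\bar\alpha.
\end{equation}
Define $\omega,\omega'$ by $\Theta=t\omega+t^{-1}\alpha$ and $\wt\Theta=t\omega'+t^{-1}\beta$; they have the constant classes $\bar\beta$ and $\bar\alpha$. By \eqref{E},
\[
(\tau-\wt\tau)E=t^2\,\E(\omega,\omega')+(\bar\beta,\beta)-(\alpha,\bar\alpha).
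\]
Since $E$ is constant on $B$, the function $t^2\E(\omega,\omega')$ is constant on the arc. It is non-zero by Lemma \ref{le:positive} at $b_0$. As $(\omega,\omega')=0$, we obtain
\begin{equation}\label{blow-up}
\res_P\Bigl(\int\!\omega\Bigr)\omega'=c/t^2\qquad\text{for a constant }c\neq0.
\end{equation}

Let $Y$ be the smooth locus of the Zariski closure of the arc $b(u)$. The period map of $L$ to a moduli space of polarized abelian varieties is algebraic, and so is constant on $Y$. Hence $L$ has finite monodromy on $Y$. On a finite \'etale cover it is a constant Hodge structure, and its flat sections are algebraic. We lift a piece of the arc to this cover, thereby identifying $L$ with its fibre at $b_0$. By Zariski density, \eqref{scaled} and \eqref{blow-up} hold on the cover, with $t$ a non-constant algebraic function.

Restrict to an algebraic curve on which $t$ is non-constant. Then $t$ tends to zero at some puncture of that curve. By \eqref{blow-up}, Proposition \ref{pr:degeneration} applies with $U=\bar\beta$ and $U'=\bar\alpha$. This contradicts \eqref{separated}.
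\end{proof}

\section{Twistor lifts and almost complex maps to the $6$-sphere}\label{sec:applications}

\subsection{Minimal tori of generic conformal type}
A harmonic map into $\CP^n$ is nilconformal if and only if it is weakly conformal. Isotropic maps have finite uniton number in the sense of \cite{uhlenbeck}, and maps of finite uniton number are nilconformal, see \cite[\S3.1]{SW}. Combining Theorem \ref{th:main} with the descriptions of isotropic maps in \cite{eells-wood,calabi,barbosa}, we obtain the following.

\begin{corollary}\label{co:class}
Let $\tau\notin\X$.

{\rm (i)} For a harmonic map $M_\tau\to\CP^n$, the properties of being weakly conformal, nilconformal, of finite uniton number and isotropic are equivalent.

{\rm (ii)} The full branched minimal immersions $M_\tau\to\CP^n$ are precisely the Gauss bundles $G^{(j)}(\chi)$, $0\le j\le n$, of the full holomorphic maps $\chi:M_\tau\to\CP^n$.

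{\rm (iii)} Every branched minimal immersion of $M_\tau$ into a unit sphere is full in a totally geodesic sphere $S^{2m}$ of even dimension. It is the projection of a horizontal holomorphic curve in $\mathrm{SO}(2m+1)/\mathrm U(m)$, for a suitable orientation of $S^{2m}$, and its area is an integer multiple of $4\pi$.
\qed
\end{corollary}

\begin{example}
The exceptional set cannot be taken to be nowhere dense. Indeed, the Clifford torus is a non-isotropic minimal immersion of $M_{\ii}$ into $S^3$, and $M_\tau$ covers $M_{\ii}$ whenever $\tau\in\Q(\ii)$.
\end{example}

\subsection{Almost complex tori and maps into $G_2/\mathrm{SO}(4)$}
Almost complex maps into $S^6$ are weakly conformal and harmonic. They are divided in \cite{BVW} into four types. Types (I) and (IV) are the superminimal ones, which are full in $S^6$ or lie in a totally geodesic $S^2$, respectively.

\begin{corollary}
Let $\tau\notin\X$. Then every non-constant almost complex map $M_\tau\to S^6$ is of type {\rm(I)} or {\rm(IV)}. Further, every harmonic map $\varphi:M_\tau\to G_2/\mathrm{SO}(4)$ such that $\varphi$ and $\varphi^\perp$ are strongly conformal and $G^{(1)}(\varphi)$ has rank one is of finite uniton number.
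\end{corollary}

\begin{proof}
The first statement is a special case of Theorem \ref{th:main}. By \cite[Example 5.7 and Theorem 5.8]{SW}, the map $\varphi$ is obtained by adding unitons to an almost complex map, possibly constant. The second statement now follows from \cite[Remark 5.6]{SW}.
\end{proof}

\begin{remark}
In particular, the construction of \cite[Proposition 5.5 and Example 5.10]{SW} can give nilconformal harmonic tori in $G_2/\mathrm{SO}(4)$ which are not of finite uniton number only for conformal structures in $\X$.
\end{remark}

\section{Degeneration proofs}\label{sec:degeneration}

We use the notation of Proposition \ref{pr:degeneration}. The limits of differentials which appear below are twisted differentials in the sense of \cite{BCGGM}; we derive the few properties that we need.

\subsection{Levels}
After a base change, the family extends over a disc about the puncture, with coordinate $q$, to one with smooth total space and reduced nodal central fibre. We may assume that $P$, $Q$ and the zeros of $\omega$ and $\omega'$ extend to sections which avoid the nodes, with distinct sections disjoint. Let $X_P$ and $X_Q$ be the components of the central fibre met by $P$ and $Q$.

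The classes in $L$ are invariant under monodromy, so they are zero on the vanishing cycles. Restriction thus gives a map $r_X:L\to H^1(X,\Q)$ for each (normalized) component $X$. Since $L$ is a pure substructure of weight one of the limit mixed Hodge structure \cite{schmid}, the $r_X$ are morphisms of Hodge structures and their direct sum is injective.

Along a component $X$, write
\[
\omega=q^{-a(X)}\bigl(\omega_X+O(q)\bigr),\qquad\omega'=q^{-a'(X)}\bigl(\omega'_X+O(q)\bigr),
\]
with $\omega_X,\omega'_X$ non-zero meromorphic differentials on $X$. We call $a(X)$ the \emph{level} of $X$. The following observations apply equally to $\omega'$, with $Q$ in place of $P$.

(a) The periods of $\omega$ are constant. So $\omega_X$ has no residues, is exact if $a(X)\ne0$, and has class $r_XU$ if $a(X)=0$. If $r_XU\neq0$, then $a(X)\ge0$.

(b) Each $\omega_X$ has a pole, since a non-zero holomorphic differential is neither exact nor of class $(0,1)$.

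(c) Near a node $ww'=q$, with $w$ a coordinate on $X$ and $w'$ on $X'$, we have $\omega=q^{-a(X)}w^m\cdot(\text{unit})\cdot\dd w/w$. Here $m\neq0$, by (a), and $a(X')=a(X)-m$. If $m>0$, then $\omega_X$ has order $m-1$ at the node and $\omega_{X'}$ has a pole of order $m+1$. Thus the poles of $\omega_X$, other than $P$, are the nodes leading to higher levels; we call these \emph{ascending}.

By (b) and (c), every ascending path in the dual graph can be continued until it reaches $X_P$. So $X_P$ is the unique component of highest level.

\begin{lemma}\label{le:tree}
If $a(X)>0$, then $X$ is rational, $\omega_X=\dd x$ for a function $x$ of degree one, and every node on $X$ is separating. Further, $r_XU\neq0$ implies $a(X)=0$.
\end{lemma}

\begin{proof}
We prove the first statement by downward induction on the level. If $X=X_P$, the only pole of $\omega_X$ is the double pole $P$. Otherwise, each ascending node of $X$ lies on a higher component, so it is separating and has $|m|=1$. Each such node separates $X$ from $X_P$, so there is just one, and again $\omega_X$ has a single pole, which is double. Since $\omega_X$ is exact, it is the differential of a function $x$ of degree one.

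Suppose that $X$ lies on a simple cycle of the dual graph. No component on this cycle is higher than $X$, by induction. If another had the same level, the ascending paths from the two components to $X_P$ would show that the ascending node of $X$ is not separating. So all the others are lower. If the cycle meets $X$ in the nodes $n_1\ne n_2$, the period of $\omega$ over a corresponding loop is $\pm q^{-a(X)}\bigl(x(n_1)-x(n_2)+o(1)\bigr)$. This is unbounded, a contradiction.

The last statement now follows from (a), as $r_X=0$ when $X$ is rational.
\end{proof}

\subsection{Proof of Proposition \ref{pr:degeneration}}
Let $\mathcal T$ and $\mathcal T'$ be the sets of components with $a>0$ and with $a'>0$, respectively. If non-empty, they are connected and contain $X_P$ and $X_Q$, respectively. Since $\res_P(\int\omega)\,\omega'=O\bigl(q^{-a(X_P)-a'(X_P)}\bigr)$, the hypothesis gives
\begin{equation}\label{levels}
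a(X_P)+a'(X_P)>0.
\end{equation}

We claim that \emph{$\mathcal T\cup\mathcal T'$ is connected and contains both $X_P$ and $X_Q$}. If $a(X_P)\le0$, then $\mathcal T$ is empty and $X_P\in\mathcal T'$, so this is clear. It is also clear if $X_Q\in\mathcal T$. Otherwise, follow a path from $X_P$ to $X_Q$ which is ascending for $a'$. By Lemma \ref{le:tree}, each step starting in $\mathcal T$ lowers $a$ by exactly one, while it raises $a'$ by at least one. At the first component outside $\mathcal T$ we therefore have $a=0$ and, by \eqref{levels}, $a'>0$. This component lies in $\mathcal T'$, which proves the claim.

All components in $\mathcal T\cup\mathcal T'$ are rational, and all their nodes are separating. Let $X\ne X_P$ be a component in this set or adjacent to it. The node by which one leaves $X$ towards $X_P$ is separating, so it is the only ascending node of $X$. A differential on a rational curve whose only pole is a double pole has no zeros. So, by (c) and induction on the distance from $X_P$, the only pole of $\omega_X$ is a double pole at that node. The same holds for $\omega'_X$ and the node leading towards $X_Q$.

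Now choose a component $X$ with $r_XU\neq0$. It has positive genus, so it is not in $\mathcal T\cup\mathcal T'$. By Lemma \ref{le:tree}, $a(X)=0$, so its ascending nodes lead to $\mathcal T$. Thus $X$ is adjacent to $\mathcal T\cup\mathcal T'$, and a single node $n$ separates it from both $X_P$ and $X_Q$. Hence $\omega_X$ and $\omega'_X$ each have a double pole at $n$ and no other pole. As the genus is positive, $\omega'_X$ is not exact, so $a'(X)=0$ and $\omega'_X$ has class $r_XU'$.

For some $\kappa\ne0$, the differential $\omega'_X-\kappa\,\omega_X$ is holomorphic. Its class is of type $(0,1)$, so it vanishes, and $r_XU'=\kappa\,r_XU$. Let $r_X^*$ be the adjoint of $r_X$ with respect to the intersection forms; since $r_X$ commutes with $C$, it is also the adjoint for $h$. Then $p=r_X^*r_X$ is a Hodge endomorphism of $L$, and
\[
h(pU,U')=h(r_XU,r_XU')=\bar\kappa\,h(r_XU,r_XU)\neq0.
\]
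This proves Proposition \ref{pr:degeneration}, and so completes the proof of Theorem \ref{th:main}. \qed

\end{document}
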